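\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,mathtools}
\usepackage{enumitem}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\G}{\mathcal G}
\newcommand{\V}{\mathcal V}
\newcommand{\ii}{\mathrm i}
\newcommand{\one}{\mathbf 1}
\newcommand{\U}{\mathrm U}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\PU}{\mathrm{PU}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\norm}[1]{\left\lVert#1\right\rVert}
\numberwithin{equation}{section}

\title[Word maps on unitary groups]
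{Larsen's question and a sharp bound for word maps on unitary groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Larsen asked whether every nontrivial word map is surjective on $\SU(n)$
for all large $n$. We show that the answer is negative: the word
$[x,yx^ky^{-1}]$ is surjective on $\SU(n)$ exactly when $\gcd(k,n)=1$.
We then prove that the failure is small for every word. Each element of
$\SU(n)$ lies within $C/n$ of a value in operator norm, and the order
$1/n$ is optimal. Each element whose spectrum has no gap longer than a
constant depending on the word is itself a value, so the omitted
elements have Haar measure at most $Ce^{-cn^2}$. In $\PU(n)$, only
elements with asymptotically finite spectrum can be omitted.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

In a matrix algebra, one commutator reaches everything that the trace
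allows. This is Shoda's theorem \cite{Shoda}. The question of Johnson,
Ozawa and Schechtman \cite{JOS}, whether it holds with dimension-free
norm bounds, was settled in \cite{DIC,Tran}. Wen, Fang and Yao
\cite{WFY} proved the single commutator theorem in type $\mathrm{II}_1$
factors, and Wang \cite{Wang} made it uniform over all finite
von Neumann algebras. The multiplicative counterparts are due to Got\^o
\cite{Goto} for $\SU(n)$ and to Wang, Wang and Zhang \cite{WWZ} for the
unitary group of a type $\mathrm{II}_1$ factor.

These results suggest that in large dimension the trace, or the
determinant, should remain the only obstruction when the commutator is
replaced by a more complicated expression. For multilinear polynomials
this was recently confirmed in \cite{ALK}. For group words it is a
question of Larsen. A word $w$ in the free group $F$ on
$x_1,\dots,x_d$ defines a map $G^d\to G$ on every group $G$, whose image
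we denote by $w(G)$. In 2008 Larsen asked whether, for each $w\ne1$,
\begin{equation}\label{eq:larsen}
w(\SU(n))=\SU(n)\qquad\text{for all sufficiently large }n;
\end{equation}
see \cite{ET,ST}. For fixed $n$ the image is Zariski dense
\cite{Borel}, but it can lie in an arbitrarily small neighborhood of the
identity \cite{Thom}. Elkasapy and Thom \cite{ET} proved surjectivity
for infinitely many $n$ when $w$ is not in the second derived subgroup
of $F$. For arbitrary nontrivial words and large $n$, Hui, Larsen and
Shalev \cite{HLS} showed that every element is a product of two values.
Schneider and Thom \cite{ST} showed that the image is asymptotically
dense in the normalized rank metric.

Our first theorem answers Larsen's question in the negative.

\begin{theorem}\label{thm:counter}
Let $k\ge1$ and $w_k=[x,\,yx^ky^{-1}]$. Then $w_k(\SU(n))=\SU(n)$ if and
only if $\gcd(k,n)=1$. Moreover, for every even $n$,
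\[
\norm{w_2(x,y)-e^{2\pi\ii/n}I}\ge\frac2n\qquad(x,y\in\SU(n)).
\]
\end{theorem}

The obstruction is elementary. Most of the paper is devoted to showing
that \eqref{eq:larsen} is nevertheless very close to being true, with no
restriction on the word. The second theorem gives the correct uniform
statement.

\begin{theorem}\label{thm:approx}
For every $w\ne1$ there is a constant $C$ such that, for every $n$ and
every $g\in\SU(n)$, there are $h,h'\in w(\SU(n))$ with
\[
\norm{g-h}\le\frac Cn,\qquad \rank(g-h')\le C.
\]
\end{theorem}

By Theorem~\ref{thm:counter}, neither bound can be improved in order.

The third theorem produces exact values. For a sequence
$g_i\in\SU(n_i)$, let $\Lambda$ be the set of points $z$ of the unit
circle such that, for every neighborhood of $z$, the number of
eigenvalues of $g_i$ in that neighborhood tends to infinity. This set
is closed. It contains the support of the limiting spectral
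distribution, when the latter exists.

\begin{theorem}\label{thm:exact}
Let $w\ne1$, and let $g_i\in\SU(n_i)$ and $\Lambda$ be as above.
\begin{enumerate}[label=\textup{(\alph*)}]
\item If $\Lambda$ accumulates at $1$ from both sides, then
$g_i\in w(\SU(n_i))$ for all large $i$.
\item If $\Lambda$ is infinite, then the image of $g_i$ in $\PU(n_i)$
belongs to $w(\PU(n_i))$ for all large $i$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:dense}
For every $w\ne1$ there are $\eta,c,C>0$ with the following property,
for every $n$. If the spectrum of $g\in\SU(n)$ meets every arc of length
$\eta$, then $g\in w(\SU(n))$. The complement of $w(\SU(n))$ has Haar
measure at most $Ce^{-cn^2}$.
\end{corollary}

The analogue of \eqref{eq:larsen} for $\PU(n)$ is not decided here.
Theorem~\ref{thm:counter} does not refute it, and
Theorem~\ref{thm:exact} reduces it to sequences with $\Lambda$ finite.

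The general plan resembles that of \cite{DIC,Wang}, where an operator is
cut into corners of trace zero and solutions on the corners are
assembled, although no result of those papers is used. Here we cut the
spectrum into classes of determinant one. On such classes the equation
is solved by monomial matrices. This method goes back to Got\^o and was
developed in \cite{ET,ST}; its formulation through cochains on covers
follows \cite{ST}. We add two ingredients. The first is a family of
covers of all large degrees for which the number of classes is bounded.
The second is a way of moving determinant from one class to another
without disturbing the remaining eigenvalues.

Section~\ref{sec:prelim} fixes notation and states the results we
quote. Section~\ref{sec:counter} proves Theorem~\ref{thm:counter}.
Section~\ref{sec:model} constructs the covers and proves
Theorem~\ref{thm:approx}. In Section~\ref{sec:transfer} we perturb the
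monomial matrices by plane rotations and compute the resulting level
repulsion. Section~\ref{sec:assembly} combines a bounded number of these
rotations to prove Theorem~\ref{thm:exact}. Section~\ref{sec:conclusion}
derives the consequences.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation and monomial matrices}
We write $\norm\cdot$ for the operator norm, $[u,v]=uvu^{-1}v^{-1}$ and
$\T=\R/2\pi\Z$. For $\theta\in\T$, $|\theta|$ is the distance to $0$.
Small elements of $\T$ are identified with small real numbers. The
\emph{angles} of a unitary matrix are the arguments of its eigenvalues,
counted with multiplicity. For a set $Y$, $\Z[Y]$ and $\R[Y]$ denote
the finitely supported functions, and $\one_y$ is the indicator of $y$.

If $w\notin[F,F]$, setting all but one variable equal to $I$ gives a
nonzero power map, which is surjective on $\SU(n)$ and on $\U(n)$. We
therefore assume throughout that
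\[
1\ne w=x_{\nu_\ell}^{\sigma_\ell}\cdots x_{\nu_1}^{\sigma_1}\in[F,F],
\qquad \sigma_j=\pm1.
\]
Multiplying the variables by scalars does not change the value of $w$,
so $w(\U(n))=w(\SU(n))$. This set is invariant under unitary
conjugation and under complex conjugation.

Call a left $F$-set $Y$ \emph{admissible} if $w$ acts trivially on it.
Its edge set is $E(Y)=Y\times\{1,\dots,d\}$, where $(y,\nu)$ has label
$\nu$ and runs from $y$ to $x_\nu y$. Put $u_0=1$ and
$u_j=x_{\nu_j}^{\sigma_j}u_{j-1}$. The \emph{path of $y$} is the closed
path $u_0y,\dots,u_\ell y$. Its $j$th edge is
\[
e_j(y)=\begin{cases}(u_{j-1}y,\nu_j),&\sigma_j=1,\\
(u_jy,\nu_j),&\sigma_j=-1.\end{cases}
\]
For each $j$, the map $e_j$ is a bijection from $Y$ onto the edges with
label $\nu_j$. Define $\partial:\Z[Y]\to\Z[E(Y)]$, and its transpose
$\delta$ on functions $\varphi$ from $E(Y)$ to $\T$ or $\R$, by
\[
\partial\one_y=\sum_j\sigma_j\one_{e_j(y)},\qquad
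\delta\varphi(y)=\sum_j\sigma_j\varphi(e_j(y)).
\]
All exponent sums of $w$ vanish. Hence
\begin{equation}\label{eq:sumzero}
\sum_y\delta\varphi(y)=0\qquad\text{for finitely supported }\varphi.
\end{equation}

Let $(\xi_y)$ be the standard basis of $\ell^2(Y)$. Given
$\varphi:E(Y)\to\T$, define unitaries by
$a_\nu(\varphi)\xi_y=e^{\ii\varphi(y,\nu)}\xi_{x_\nu y}$. Then
\begin{equation}\label{eq:monomial}
w\bigl(a_1(\varphi),\dots,a_d(\varphi)\bigr)\xi_y
=e^{\ii\delta\varphi(y)}\xi_y.
\end{equation}
For finite $Y$, Pontryagin duality gives two facts. A function
$\theta:Y\to\T$ lies in the range of $\delta$ if and only if it
annihilates $\ker\partial$. An element of $\Z[E(Y)]$ annihilates the
kernel of $\delta$ on $\T^{E(Y)}$ if and only if it lies in
$\partial\Z[Y]$.

\subsection{Three quoted results}

\begin{theorem}[Bhatia--Davis \cite{BD}]\label{thm:BD}
The eigenvalues of two unitary matrices $u,u'$ of the same size can be
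matched bijectively so that matched eigenvalues differ by at most
$\norm{u-u'}$.
\end{theorem}

\begin{theorem}[Farkas--Snider \cite{FS}]\label{thm:FS}
If $\Gamma$ is a torsion-free polycyclic-by-finite group, then
$\Z\Gamma$ has no zero divisors.
\end{theorem}

\begin{theorem}[Hall \cite{Hall}]\label{thm:Hall}
Every nonzero element of a finitely generated $\Z[T,T^{-1}]$-module has
nonzero image in some finite quotient module.
\end{theorem}

\section{The central obstruction}\label{sec:counter}

\begin{proof}[Proof of Theorem~\ref{thm:counter}]
Put $h=2\pi/n$ and $\zeta=e^{\ii h}$, so that $\zeta I\in\SU(n)$. Given
$x,y$, write $u=x$ and $v=yx^ky^{-1}$.

Suppose that $[u,v]=\zeta I$. Then $uvu^{-1}=\zeta v$ and
$vu^{-1}v^{-1}=\zeta u^{-1}$. The spectra of $u$ and $v$ are therefore
invariant under multiplication by $\zeta$, and each is a coset of the
group of $n$th roots of unity. In particular, $v$ has $n$ distinct
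eigenvalues, whereas $u^k$ has $n/\gcd(k,n)$. Since $v$ is conjugate to
$u^k$, we get $\gcd(k,n)=1$.

Conversely, let $\gcd(k,n)=1$. On $\ell^2(\Z/n)$ take $x\xi_j=\xi_{j+1}$
and $y\xi_j=e^{\ii\beta_j}\xi_j$, and put
$\gamma_j=\beta_{j+k}-\beta_j$. Then $v\xi_j=e^{\ii\gamma_j}\xi_{j+k}$
and
\[
[u,v]\,\xi_{j+k}=e^{\ii(\gamma_{j-1}-\gamma_j)}\xi_{j+k}.
\]
Both difference operators are bijective on the real vectors with sum
zero. Every element of $\SU(n)$ is conjugate to a diagonal matrix whose
arguments form such a vector, so $w_k$ is surjective.

Finally, let $k=2$ and let $n$ be even. Suppose that
$\norm{[u,v]-\zeta I}=2\sin(\gamma/2)$ with $0\le\gamma<h/3$. Apply
Theorem~\ref{thm:BD} to $uvu^{-1}$ and $\zeta v$. It gives a permutation
of the angles of $v$ that advances each of them by an amount in
$[h-\gamma,h+\gamma]$. Every cycle of this permutation winds at least
once around the circle, so its length exceeds $3n/4$. Thus there is only
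one cycle. Its total advance is less than $4\pi$, so it winds exactly
once. Consequently all gaps between consecutive angles of $v$ lie in
$[h-\gamma,h+\gamma]$. The same argument applies to $u^{-1}$, and hence
to $u$.

List the angles of $u$ as an increasing real sequence with
$\alpha_{j+n}=\alpha_j+2\pi$, and put
$b_j=\alpha_{j+n/2}-\alpha_j-\pi$. Then
\[
b_{j+n/2}=-b_j,\qquad |b_{j+1}-b_j|\le2\gamma,
\]
so $|b_j|\le\gamma$ for some $j$. The angles $2\alpha_j$ and
$2\alpha_{j+n/2}$ of $u^2$ are then at distance at most
$2\gamma<h-\gamma$. This is impossible, because $u^2$ is conjugate to
$v$. Hence $\norm{[u,v]-\zeta I}\ge2\sin(\pi/3n)\ge2/n$.
\end{proof}

\begin{remark}
The first argument does not use unitarity, so it also applies to
$\mathrm{SL}_n(\C)$. Similarly, if $w_2(x,y)=-I$, then the spectra of
$u$ and $v$ are symmetric under negation, and every eigenvalue of $u^2$
has even multiplicity. The dimension is then divisible by $4$. Thus
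$w_2$ also fails to be surjective on $\mathrm{SO}(4j+2)$ and on
$\mathrm{Sp}(2j+1)\subseteq\U(4j+2)$, for every $j$.
\end{remark}

\section{Periodic covers and the uniform bound}\label{sec:model}

\subsection{Construction of the covers}
We first find an infinite admissible $F$-set with a cocompact
translation, on which $\partial$ is injective. Property (c) below is
needed only in Section~\ref{sec:transfer}.

\begin{proposition}\label{prop:model}
For every prime $p$ there are an admissible $F$-set $Y$ and a
permutation $T$ of $Y$, commuting with $F$, such that:
\begin{enumerate}[label=\textup{(\alph*)}]
\item $T$ generates a free action of $\Z$ with $q$ orbits, where $q$ is
a power of $p$;
\item $\partial$, viewed as a $dq\times q$ matrix over $\Z[T,T^{-1}]$,
has a nonzero $q\times q$ minor;
\item for all $j,j'$, whether $e_j(y)=e_{j'}(y)$ does not depend on
$y\in Y$.
\end{enumerate}
\end{proposition}

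\begin{proof}
Put $H_0=F$ and $H_{j+1}=[H_j,H_j]H_j^p$. These are normal subgroups of
$p$-power index. Their intersection is trivial, since $F$ is residually
a finite $p$-group. Let $j$ be maximal with $w\in[H_j,H_j]$, and set
\[
H=H_j,\qquad N=[H,H],\qquad \Gamma=F/N,\qquad A=H/N,\qquad q=[F:H].
\]
Then $w\in N$. Since $N\subseteq H_{j+1}$, maximality gives
$w\notin[N,N]$. The group $A$ is finitely generated free abelian, and
it is normal of index $q$ in $\Gamma$.

The group $\Gamma$ is torsion-free; we recall the standard argument.
Suppose that $f\in F$ has finite order modulo $N$, and put
$H'=\langle f,H\rangle$. A power of $f$ lies in $N\subseteq[H',H']$. As
$H'$ is free, its abelianization is torsion-free, so $f\in[H',H']$.
Since $H'/H$ is cyclic, $f\in H$, and then $f\in N$ because $A$ is
torsion-free.

Left multiplication makes $\Gamma$ an admissible $F$-set. Its graph has
first homology $N/[N,N]$, in which $\partial\one_1$ represents $w$.
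Thus $\partial\one_1\ne0$. The map $\partial$ commutes with right
multiplication by $\Gamma$, so it is multiplication by a nonzero column
over $\Z\Gamma$. By Theorem~\ref{thm:FS} it is injective. Viewed as a
$dq\times q$ matrix over the commutative domain $\Z A$, it therefore
has a nonzero $q\times q$ minor $\Delta$.

Consider the $\Gamma$-conjugates of the elements $u_j^{-1}u_{j'}N$ that
lie in $A\setminus\{1\}$. There are finitely many, since $A$ is abelian
and normal of finite index. Choose a surjective homomorphism
$\psi:A\to\Z$ that is nonzero on each of them and injective on the
support of $\Delta$. Let $Y$ be the set of left cosets of $\ker\psi$ in
$\Gamma$, and let $T$ be right multiplication by an element of
$\psi^{-1}(1)$. Then (a) holds. The matrix of $\partial$ on $Y$ is
obtained by applying $\psi$, which does not kill $\Delta$; this is (b).
For $y=\gamma\ker\psi$, we have $u_jy=u_{j'}y$ exactly when
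$\gamma^{-1}u_j^{-1}u_{j'}\gamma\in\ker\psi$. By the choice of $\psi$,
this means $u_j^{-1}u_{j'}\in N$, which proves (c).
\end{proof}

For $k\ge1$, the quotient $Y_k=Y/\langle T^k\rangle$ is an admissible
$F$-set with $qk$ points. Functions on $Y_k$ or on its edges are also
regarded as periodic functions on $Y$ or on its edges. Let $M\ge1$ be a
common multiple of the orders of all roots of unity at which the minor
in (b) vanishes. We call the orbits of $T^M$ in $Y_k$ its
\emph{classes}. There are at most $qM$ classes, and each has at least
$k/M$ points.

\begin{lemma}\label{lem:classes}
If $\theta:Y_k\to\T$ has sum zero on every class, then
$\theta=\delta\varphi$ for some $\varphi:E(Y_k)\to\T$.
\end{lemma}

\begin{proof}
Decompose the complex functions on $Y_k$ into eigenspaces of $T$. On
the eigenspace for a $k$th root of unity $\omega$, the map $\partial$
is given by the matrix in (b) evaluated at $\omega$. It is injective
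there unless $\omega^M=1$. Hence every element of $\ker\partial$ is
constant on classes, and is annihilated by $\theta$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:approx}}

\begin{proof}
Let $Y$ and $Y'$ be given by Proposition~\ref{prop:model} for $p=2$ and
$p=3$, with $q$ and $q'$ orbits. Since $q$ and $q'$ are coprime, every
$n\ge3qq'$ can be written as $qk+q'k'$ with $k\ge n/3q$ and
$k'\ge n/3q'$. The $n$-point set $Y_k\sqcup Y'_{k'}$ has at most $C_0$
classes, each of size at least $n/C_0$, where $C_0$ depends only on $w$.

Conjugate $g$ to a diagonal matrix indexed by this set. On each class,
represent the sum of the angles by a number $s\in[-\pi,\pi]$. Subtracting
$s$ evenly from the angles of that class gives a diagonal matrix $h$
with $\norm{g-h}\le\pi C_0/n$. Subtracting $s$ from a single angle gives
a diagonal matrix $h'$ with $\rank(g-h')\le C_0$. Both are values of
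$w$, by Lemma~\ref{lem:classes} and \eqref{eq:monomial}. The dimensions
$n<3qq'$ are covered by enlarging the constant.
\end{proof}

\subsection{Local control of the phases}
From now on we fix one pair $(Y,T)$, with its constants $q$ and $M$.
The inverse of $\delta$ on $Y_k$ need not be bounded as $k$ grows. The
next lemma uses the freedom in the choice of $\varphi$ to keep it small
on a prescribed finite set.

\begin{lemma}\label{lem:local}
Let $P\subseteq E(Y)$ be finite and let $\eta>0$. There are $k_0\ge1$,
a finite set $Q\subseteq Y$ and $\eta'>0$ with the following property.
If $k_0\mid k$, and if $\theta:Y_k\to\T$ lies in the range of $\delta$
and satisfies $|\theta|<\eta'$ on $Q$, then $\theta=\delta\varphi$ for
some $\varphi:E(Y_k)\to\T$ with $|\varphi|\le\eta$ on $P$.
\end{lemma}

\begin{proof}
On $\T^P$, let $\Psi$ be a power of $\prod_{e\in P}(1+\cos\varphi(e))$,
normalized to have mean one. For a sufficiently high power,
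$\Psi\le1/2$ whenever $|\varphi(e)|>\eta$ for some $e\in P$. Write
\[
\Psi(\varphi)=\sum_{c\in\mathcal C}\Psi_c\,e^{\ii\langle\varphi,c\rangle},
\qquad \Psi_c\ge0,\quad\Psi_0=1,
\]
with $\mathcal C\subseteq\Z[P]$ finite.

For each $c\in\mathcal C\cap\partial\Z[Y]$ choose $b_c\in\Z[Y]$ with
$c=\partial b_c$. Let $Q$ contain the supports of all $b_c$. Choose
$\eta'$ so that $|\theta|<\eta'$ on $Q$ implies
$|\langle\theta,b_c\rangle|\le\pi/2$ for each of them.

Every other $c\in\mathcal C$ is nonzero in the finitely generated
$\Z[T,T^{-1}]$-module $\mathcal B=\Z[E(Y)]/\partial\Z[Y]$. By
Theorem~\ref{thm:Hall}, all of these elements survive in one finite
quotient, on which $T$ has some order $k_0$. If $k_0\mid k$, they
therefore survive in
\[
\mathcal B/(T^k-1)\mathcal B=\Z[E(Y_k)]/\partial\Z[Y_k].
\]

Now average $\Psi$ over the solutions of $\delta\varphi=\theta$ on
$Y_k$, which form a coset of the compact group $\ker\delta$. The
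elements $c\notin\partial\Z[Y]$ define nontrivial characters of this
group and contribute zero. Each remaining $c$ contributes
$\Psi_ce^{\ii\langle\theta,b_c\rangle}$, which has nonnegative real
part, and $c=0$ contributes $1$. The average is thus at least $1$, so
$\Psi(\varphi)>1/2$ for some solution.
\end{proof}

\section{Transfer of determinant}\label{sec:transfer}

The values in Lemma~\ref{lem:classes} have determinant one on every
class. To remove this restriction we must leave the monomial matrices.
We do so at finitely many edges.

\subsection{Plane rotations}
By Proposition~\ref{prop:model}(b), $\partial\one_y\ne0$ for $y\in Y$.
Hence there is an index $j_0$ with
\[
\kappa:=\sum_{j\in J}\sigma_j\ne0,\qquad
J=\{j:e_j(y)=e_{j_0}(y)\}.
\]
By Proposition~\ref{prop:model}(c), $J$ and $\kappa$ do not depend on
$y$. Put $\nu=\nu_{j_0}$.

Let $Z$ be a disjoint union of finitely many copies of $Y$ and finitely
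many fixed points of $F$. For $s\in Z$ put
\[
e(s)=e_{j_0}(s),\qquad
C(s)=\{y\in Z:e(s)\text{ lies on the path of }y\}.
\]
The set $C(s)$ contains $s$ and has at most $\ell$ points. Each point
lies in at most $\ell$ of these sets. For a fixed point $p$ we have
$C(p)=\{p\}$, and $\delta\varphi(p)=0$ for every $\varphi$.

A \emph{pair} is an ordered pair $G=(s,s')$, with $s$ in a copy of $Y$
and $C(s)\cap C(s')=\emptyset$. Write $C_G=C(s)\cup C(s')$. Pairs are
\emph{disjoint} if their sets $C_G$ are disjoint. If $e(s)=(b,\nu)$ and
$e(s')=(b',\nu)$, let $R_G(\tau)$ be the rotation
\[
\xi_b\mapsto\cos\tau\,\xi_b+\sin\tau\,\xi_{b'},\qquad
\xi_{b'}\mapsto-\sin\tau\,\xi_b+\cos\tau\,\xi_{b'},
\]
acting as the identity on the other basis vectors.

\begin{lemma}\label{lem:block}
Fix a finite family of disjoint pairs and real numbers $\tau_G$. Let
$W$ be the value of $w$ at the unitaries $a_1(\varphi),\dots,a_d(\varphi)$,
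with $a_\nu(\varphi)$ replaced by $a_\nu(\varphi)\prod_GR_G(\tau_G)$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item If $y$ lies in no $C_G$, then $W\xi_y=e^{\ii\delta\varphi(y)}\xi_y$.
\item Each $\ell^2(C_G)$ is invariant under $W$. The restriction
$W_G(\tau_G)$ depends only on $\tau_G$ and on the values of $\varphi$
on the paths of the points of $C_G$.
\item The determinant of $W_G(\tau)$ does not depend on $\tau$, and
$W_G(-\tau)$ is conjugate to $W_G(\tau)$.
\item The skew-adjoint matrix $K^G(\varphi)=W_G(0)^{-1}W_G'(0)$ has zero
diagonal. For $G=(s,s')$ we have $K^G_{s's}(0)=\kappa$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) holds because the path of $y$ meets none of the modified
edges. Fix $G=(s,s')$. For each $j$ with $\nu_j=\nu$ there are unique
points $y^j\in C(s)$ and $z^j\in C(s')$ with $e_j(y^j)=e(s)$ and
$e_j(z^j)=e(s')$. The paths of the points of $C_G$ avoid the modified
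edges of all other pairs. Hence the $j$th letter of $w$ maps the span
of the vectors $\xi_{u_{j-1}y}$, $y\in C_G$, onto the span of the
vectors $\xi_{u_jy}$, $y\in C_G$.

In these bases, both indexed by $C_G$, the $j$th letter acts by the
diagonal matrix with entries $e^{\ii\sigma_j\varphi(e_j(y))}$. When
$\nu_j=\nu$, this matrix is multiplied on one side by the rotation
through $\sigma_j\tau$ in the coordinates $y^j,z^j$. The block
$W_G(\tau)$ is the product of these $\ell$ matrices. This proves (b)
and the assertion about determinants.

Conjugation by the diagonal matrix equal to $1$ on $C(s)$ and $-1$ on
$C(s')$ reverses all the rotations. This completes (c) and shows that
$K^G$ has zero diagonal. At $\varphi=0$, the entry $K^G_{s's}$ is the
sum of $\sigma_j$ over those $j$ with $y^j=s$ and $z^j=s'$. The first
condition says that $j\in J$. It implies the second, by
Proposition~\ref{prop:model}(c) if $s'$ lies in a copy of $Y$, and
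trivially if $s'$ is a fixed point.
\end{proof}

The lemma remains valid, with the same blocks, when each copy of $Y$ is
replaced by some $Y_k$ with $k$ large. Indeed, it concerns only finitely
many paths, on which the quotient maps are then injective.

Suppose that the angles $\theta_y=\delta\varphi(y)$, $y\in C_G$, are
distinct. For small $\tau$, the corresponding angles $\Theta_y$ of
$W_G(\tau)$ are real-analytic in $(\varphi,\tau)$. They are even in
$\tau$ by Lemma~\ref{lem:block}(c). They are therefore real-analytic
functions of $\varphi$ and $t=\tau^2$, defined also for small negative
$t$. Write
\[
\Theta_y(\varphi,t)=\theta_y+t\,v_G(y)+O(t^2).
\]
We regard $v_G$, which depends on $\varphi$, as an element of $\R[Z]$
supported on $C_G$. It has sum zero, again by Lemma~\ref{lem:block}(c).

To compute it, expand $W_G(\tau)=W_G(0)(I+\tau K^G+\tau^2L+\cdots)$.
The second-order perturbation formula for a simple eigenvalue gives
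\[
\ii v_G(y)=L_{yy}-\sum_{y'\ne y}
\frac{|K^G_{yy'}|^2}{e^{\ii(\theta_y-\theta_{y'})}-1}.
\]
Taking imaginary parts, we obtain
\begin{equation}\label{eq:repulsion}
v_G(y)=\operatorname{Im}L_{yy}+\frac12\sum_{y'\ne y}|K^G_{yy'}|^2
\cot\frac{\theta_y-\theta_{y'}}2 .
\end{equation}
The matrices $K^G$ and $L$ are bounded independently of $\varphi$. Now
let $\theta_s=\lambda$ and $\theta_{s'}=0$, and keep the other angles on
$C_G$ fixed, distinct and nonzero. Then \eqref{eq:repulsion} gives
\begin{equation}\label{eq:direction}
\lambda\,v_G=|K^G_{s's}(\varphi)|^2\,(\one_s-\one_{s'})+O(\lambda)
\qquad(\lambda\downarrow0),
\end{equation}
uniformly over all $\varphi$ with these angles. Thus the rotation mainly
moves angle from $s'$ to $s$.

\subsection{A spanning family of pairs}
A finitely supported change of $\varphi$ alters the angles by an element
of $\delta\R[E(Y)]$. What cannot be achieved in this way is measured by
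\[
\V=\R[Y]/\delta\R[E(Y)].
\]
By Proposition~\ref{prop:model}(b), $\V$ is a finitely generated torsion
module over $\R[T,T^{-1}]$. It is therefore finite-dimensional. By
\eqref{eq:sumzero}, summation over $Y$ is a well-defined functional on
$\V$. Let $\V_0$ be its kernel.

A finite family of vectors \emph{positively spans} a space if every
vector is a nonnegative combination of them. This property is preserved
by positive rescaling and by small perturbations.

\begin{lemma}\label{lem:span}
There is a finite family $\G_0$ of disjoint pairs in $Y$ such that the
vectors $\one_s-\one_{s'}$, $(s,s')\in\G_0$, positively span $\V_0$.
\end{lemma}

\begin{proof}
We first show that, for every finite $D\subseteq Y$, there is a finite
family of disjoint pairs that avoids $D$ and spans $\V_0$ linearly.

Suppose that the pairs chosen so far span a proper subspace. Take a
functional $z$ on $\V$ that vanishes on this subspace but not on $\V_0$,
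and view it as a nonconstant function on $Y$. It is not constant outside
any finite set. Indeed, $T$ acts invertibly on $\V$, so every translate
of a finite spanning set of points again spans $\V$. A functional that
agrees with a constant on such a translate is that constant.

For all but finitely many $s$, the set $C(s)$ avoids $D$ and the pairs
already chosen. Among these points choose $s_1,s_2$ with
$z(s_1)\ne z(s_2)$, and then $s_3$ with $C(s_3)$ disjoint from
$C(s_1)\cup C(s_2)$. One of the pairs $(s_1,s_3)$ and $(s_2,s_3)$
enlarges the span. Since $\V_0$ is finite-dimensional, the process
terminates.

Now take two such families, disjoint from each other. Express minus the
sum of the vectors of the first family as a linear combination of those
of the second. Reverse the pairs of the second family that receive
negative coefficients. The cone generated by both families then contains
a spanning set and minus its sum, so it is all of $\V_0$.
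\end{proof}

\section{Assembly and exact values}\label{sec:assembly}

In this section we regard $\Lambda$ as a subset of $\T$. Both parts of
Theorem~\ref{thm:exact} follow from the next proposition.

\begin{proposition}\label{prop:exact}
Let $g_i\in\SU(n_i)$. Suppose that:
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\Lambda$ contains arbitrarily small positive angles;
\item for every $\varepsilon>0$, the number of angles of $g_i$ in
$[-\varepsilon,0]$ tends to infinity.
\end{enumerate}
Then $g_i\in w(\SU(n_i))$ for all large $i$.
\end{proposition}

\begin{proof}
The hypotheses pass to subsequences, so it suffices to show that some
$g_i$ is a value. We pass to further subsequences freely. Note that
$0\in\Lambda$.

\smallskip
\noindent\textit{Step 1: the pairs.}
Take $\G_0$ from Lemma~\ref{lem:span}. Choose five further points
$s_1,\dots,s_5\in Y$ such that the sets $C(s_1),\dots,C(s_5)$ and $C_G$,
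$G\in\G_0$, are pairwise disjoint. Let $D$ be the union of all these
sets, and let $P$ consist of the edges on the paths of the points of $D$.

We shall use pairs of three kinds: those of $\G_0$, those formed by two
of the points $s_1,\dots,s_4$ in different copies of $Y$, and those
formed by $s_5$ and a fixed point. By Lemma~\ref{lem:block}(d) and
continuity, there is $\eta>0$ such that every such pair $G=(s,s')$
satisfies
\begin{equation}\label{eq:coupling}
|K^G_{s's}(\varphi)|\ge\tfrac12
\end{equation}
whenever $|\varphi|\le\eta$ on the copies of $P$ and $\varphi=0$ on the
edges at fixed points. The number $\eta$ does not depend on how many
copies of $Y$ are used.

Lemma~\ref{lem:local} now supplies $k_0$, $Q$ and $\eta'$. Enlarging
$k_0$ and $Q$, we may assume that $M\mid k_0$, that $D\subseteq Q$, and
that $Q$ meets every orbit of $T^M$. Put $m=qk_0$. After passing to a
subsequence, $n_i\equiv r\pmod m$ for a fixed $0\le r<m$. Let
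\[
Z=Y^1\sqcup\dots\sqcup Y^m\sqcup\{p_1,\dots,p_r\},
\]
where the $Y^c$ are copies of $Y$ and the $p_c$ are fixed points.
Superscripts indicate the copy in which a point lies.

Let $\G$ consist of the pairs of $\G_0$ in every copy, together with
\[
(s_1^c,s_2^{c+1}),\qquad(s_3^{c+1},s_4^c)\qquad(1\le c<m).
\]
For $c\le r$ put $G_c=(s_5^c,p_c)$. All these pairs are disjoint. Let
$S$ be the union of the $m$ copies of $Q$ and the fixed points.

The vectors $\one_s-\one_{s'}$, $(s,s')\in\G$, positively span the
subspace of $\V^m$ on which the total sum vanishes. Indeed, their cone
contains $\V_0$ in each copy. Modulo these subspaces, the two pairs
joining $Y^c$ and $Y^{c+1}$ move unit mass in opposite directions.

\smallskip
\noindent\textit{Step 2: the limiting angles.}
We define $\theta^\infty:S\to\Lambda\cap[0,\eta')$. For each of our
pairs $(s,s')$, put $\theta^\infty(s)=\lambda$ and $\theta^\infty(s')=0$.
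To the other points of the sets $C_G$ assign distinct elements of
$\Lambda\cap(0,\eta')$, which is possible by (i). Put $\theta^\infty=0$
on the rest of $S$.

By (i), \eqref{eq:direction} and \eqref{eq:coupling}, we can choose the
positive angle $\lambda\in\Lambda$ so small that the following holds.
For every $\varphi$ as in \eqref{eq:coupling} with
$\delta\varphi=\theta^\infty$ on the sets $C_G$,
\begin{equation}\label{eq:cone}
\begin{gathered}
(v_G)_{G\in\G}\text{ positively spans the sum-zero subspace of }\V^m,\\
v_{G_c}(p_c)<0\qquad(1\le c\le r).
\end{gathered}
\end{equation}

\smallskip
\noindent\textit{Step 3: distributing the spectrum.}
Write $n_i=q(k_1+\dots+k_m)+r$, where each $k_c$ is a multiple of $k_0$
and tends to infinity with $i$. Let $Z_i$ be the $n_i$-point set
obtained from $Z$ by replacing $Y^c$ with $Y_{k_c}$. For large $i$ we
may regard $S$ as a subset of $Z_i$. Outside the fixed points, $Z_i$ has
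$qMm$ classes. Each of them meets $S$, and their sizes tend to infinity.

We claim that the angles of $g_i$ can be enumerated by functions
$\gamma_i:Z_i\to\T$ such that
\begin{equation}\label{eq:assignment}
\gamma_i\to\theta^\infty\text{ on }S,\qquad
\gamma_i(p_c)\le0,\qquad
\sum_{y\in O}\gamma_i(y)\to0\text{ for each class }O.
\end{equation}
By a diagonal argument, it is enough to achieve accuracy
$O(\varepsilon)$ for a fixed $\varepsilon>0$ and all large $i$.

First assign angles to $S$ with accuracy $\varepsilon$, using the
definition of $\Lambda$ and, at the fixed points, hypothesis (ii).
Choose $\mu\in\Lambda\cap(0,\varepsilon)$ and put
$B=\lceil2\pi/\mu\rceil$. For each class except the last, set aside $B$
angles within $\varepsilon/B$ of $\mu$ and $B$ angles within
$\varepsilon/B$ of $0$. Fill all but $B$ of the vacant places of each
such class with angles that have not been set aside. There are enough of
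these, because the size of the last class tends to infinity.

The multiples $0,\mu,\dots,B\mu$ are $\varepsilon$-dense in $\T$. Hence
the remaining $B$ places of each class can be filled from its reserve so
that the class sum is within $2\varepsilon$ of $0$. Put all remaining
angles in the last class. Since $\det g_i=1$, the sum over that class is
within $(2qMm+r)\varepsilon$ of $0$. This proves the claim.

\smallskip
\noindent\textit{Step 4: a monomial approximation.}
Modify $\gamma_i$ by subtracting each class sum at one point of $S$ in
that class, and by replacing its values at the fixed points with $0$.
Call the result $\theta_i$. It has sum zero on every class, agrees with
$\gamma_i$ outside $S$, and tends to $\theta^\infty$ on $S$. In
particular, $|\theta_i|<\eta'$ on the copies of $Q$ for large $i$.

Apply Lemmas~\ref{lem:classes} and~\ref{lem:local} in each copy, and
take the phases at the fixed points to be zero. This gives $\varphi_i$
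on $E(Z_i)$ with $\delta\varphi_i=\theta_i$ and $|\varphi_i|\le\eta$ on
the copies of $P$. After passing to a subsequence, $\varphi_i$ converges
on these finitely many edges to some $\varphi_\infty$, for which
\eqref{eq:cone} holds.

The difference $\gamma_i-\theta_i$ is a real function on $S$ that tends
to zero. Its sum lies in $2\pi\Z$, since both $\gamma_i$ and $\theta_i$
have total sum zero in $\T$. For large $i$ it therefore belongs to
\[
\R[S]_0=\Bigl\{f\in\R[S]:\sum_yf(y)=0\Bigr\}.
\]

\smallskip
\noindent\textit{Step 5: the exact correction.}
Consider the finitely supported real functions $\alpha$ on the edges of
$Y^1\sqcup\dots\sqcup Y^m$ for which $\delta\alpha$ is supported in $S$.
Choose a finite-dimensional space $\mathcal A$ of such functions that
has the same image under $\delta$. Let $t=(t_G)$ be indexed by all our
pairs, including $G_1,\dots,G_r$. For $\varphi$ near $\varphi_\infty$
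and small $(\alpha,t)$ with $\alpha\in\mathcal A$, define a real
function on $S$ by
\[
\Phi(\varphi;\alpha,t)(y)=
\begin{cases}
\Theta_y(\varphi+\alpha,t_G)-\delta\varphi(y),&y\in C_G,\\
\delta\alpha(y),&\text{otherwise}.
\end{cases}
\]
The map $\Phi$ is real-analytic, and it depends on $\varphi$ only through
the copies of $P$. By \eqref{eq:sumzero} and Lemma~\ref{lem:block}(c),
it takes values in $\R[S]_0$. We have $\Phi(\varphi;0,0)=0$, and the
derivative of $\Phi(\varphi_\infty;\cdot)$ at the origin is
\begin{equation}\label{eq:derivative}
(\alpha,t)\longmapsto\delta\alpha+\sum_Gt_Gv_G .
\end{equation}

Let $f\in\R[S]_0$ vanish at the fixed points. By \eqref{eq:cone},
\[
f=\delta\alpha+\sum_{G\in\G}t_Gv_G,\qquad t_G\ge0,
\]
for some finitely supported $\alpha$. Then $\delta\alpha$ is supported
in $S$, so we may take $\alpha\in\mathcal A$. The vector $v_{G_c}$ is
nonzero at $p_c$ and vanishes at the other fixed points. It follows that
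\eqref{eq:derivative} is onto $\R[S]_0$. Taking
$f=-\sum_{G\in\G}v_G$ also shows that the kernel of
\eqref{eq:derivative} contains a vector with $t_G\ge1$ for all $G\in\G$.

Near the origin, the zero set of $\Phi(\varphi_\infty;\cdot)$ is thus a
manifold tangent to this kernel. It contains points $(\alpha^*,t^*)$,
arbitrarily close to the origin, at which the derivative is still onto
and $t_G^*>0$ for all $G\in\G$.

The angle at $p_c$ is zero whenever $t_{G_c}=0$. Hence
\begin{equation}\label{eq:sign}
\Phi(\varphi;\alpha,t)(p_c)=t_{G_c}\,h_c(\varphi;\alpha,t)
\end{equation}
with $h_c$ real-analytic. By \eqref{eq:cone}, each $h_c$ is negative on
a neighborhood of $(\varphi_\infty;0,0)$. Fix $(\alpha^*,t^*)$ as above
so that $(\varphi_\infty;\alpha^*,t^*)$ lies in all these neighborhoods.

For large $i$, the implicit function theorem gives a solution of
\[
\Phi(\varphi_i;\alpha,t)=\gamma_i-\theta_i
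\]
close to $(\alpha^*,t^*)$. It satisfies $t_G>0$ for $G\in\G$. Since
$\gamma_i(p_c)\le0=\theta_i(p_c)$, equation \eqref{eq:sign} also gives
$t_{G_c}\ge0$. Thus all the numbers $\tau_G=\sqrt{t_G}$ are real.

For large $i$, the finitely many edges in the supports of the elements
of $\mathcal A$ embed in $E(Z_i)$ together with the copies of $P$. Apply
Lemma~\ref{lem:block} on $Z_i$, with phases $\varphi_i+\alpha$ and
rotation angles $\tau_G$. The resulting value of $w$ has the angle
$\theta_i(y)=\gamma_i(y)$ at each $y\notin S$. At each $y\in S$ it has
the angle $\theta_i(y)+\Phi(\varphi_i;\alpha,t)(y)=\gamma_i(y)$. It is
therefore unitarily conjugate to $g_i$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:exact}}

\begin{proof}
Under the hypothesis of (a), conditions (i) and (ii) of
Proposition~\ref{prop:exact} hold.

For (b), let $\lambda_*$ be an accumulation point of $\Lambda$.
Replacing all $g_i$ by their complex conjugates if necessary, we may
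assume that $\Lambda$ accumulates at $\lambda_*$ from above. Since
$\lambda_*\in\Lambda$, there are $\varepsilon_i\to0$ such that the
number of angles of $g_i$ within $\varepsilon_i$ of $\lambda_*$ tends to
infinity. Choose a multiple $\omega_i$ of $2\pi/n_i$ with
\[
\lambda_*+\varepsilon_i\le\omega_i\le\lambda_*+\varepsilon_i+2\pi/n_i .
\]
The matrices $e^{-\ii\omega_i}g_i$ lie in $\SU(n_i)$ and satisfy (i) and
(ii). They have the same images in $\PU(n_i)$ as the $g_i$.
\end{proof}

\section{Consequences}\label{sec:conclusion}

\begin{proof}[Proof of Corollary~\ref{cor:dense}]
If no $\eta$ worked, there would be omitted elements $g_i\in\SU(n_i)$
whose spectra meet every arc of length $1/i$. For this sequence
$\Lambda$ is the whole circle, contrary to Theorem~\ref{thm:exact}(a).

By weak compactness, there are $j_1\ge1$ and $\varepsilon>0$ such that
the spectrum of $g$ meets every arc of length $\eta$ whenever
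$|\tr g^j|\le\varepsilon n$ for $1\le j\le j_1$. For $n>j_1$, each of
these traces has Haar mean zero, by invariance under the center. It is
$j\sqrt n$-Lipschitz for the Hilbert--Schmidt norm. A real
$1$-Lipschitz function on $\SU(n)$ differs from its mean by more than
$x$ with probability at most $2e^{-c_0nx^2}$, where $c_0>0$ is absolute
\cite[Theorem~4.4.27]{AGZ}. Applying this to the real and imaginary
parts of the $j_1$ traces gives the measure bound.
\end{proof}

Two subsets of $\SU(n)$ of measure greater than $1/2$ have product
$\SU(n)$. Corollary~\ref{cor:dense} therefore contains the theorem of
\cite{HLS} for these groups.

Dimension-free bounds for additive commutators pass to ultraproducts of
matrix algebras \cite{JOS,Tran}. Theorem~\ref{thm:approx} does the same
for all words, already before passing to the tracial quotient.

\begin{corollary}
Every nontrivial word map is surjective on the unitary group of the
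$C^*$-algebra $\prod_nM_n(\C)/\bigoplus_nM_n(\C)$.
\end{corollary}

\begin{proof}
By polar decomposition, a unitary in the quotient lifts to a sequence of
unitary matrices. Every element of $\U(n)$ is within $\pi/n$ of
$\SU(n)$, and hence within $(C+\pi)/n$ of a value of $w$.
\end{proof}

The constants in Corollary~\ref{cor:dense} come from compactness, and we
have no explicit bounds for them. The proof of Theorem~\ref{thm:exact}
needs many distinct eigenvalues in a short arc, both to keep the blocks
$W_G$ simple and to isolate one term in \eqref{eq:repulsion}. It does
not apply to elements with few distinct eigenvalues, such as complex
reflections. Whether every such element of $\PU(n)$ is a value for
large $n$ remains open.

\end{document}
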